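\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\U}{{\mathbb U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{All conformally invariant boundary conditions of the Gaussian free field via coin tosses on level lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the conformally invariant boundary conditions of the two-dimensional Gaussian free field (GFF). Take a GFF with zero boundary conditions and reverse the height gap on each of its boundary-touching zero-level lines, independently with probability $p$. Qian and Werner showed that $p=1/2$ gives free boundary conditions. We prove that every $p$ gives a conformally invariant boundary condition, which is not Gaussian unless $p\in\{0,1/2,1\}$. Conversely, every conformally invariant boundary condition with a finite moment of some positive order is a mixture of these. The correlation functions of the new fields are computed exactly, as ratios of Pick determinants.
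\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The level lines of the planar Gaussian free field (GFF) are SLE$_4$-type curves across which the field jumps by a fixed height gap $2\lambda$ \cite{SS,Dub}. Qian and Werner \cite{QW} discovered that these curves also link the two classical boundary conditions. The zero-level lines of a Dirichlet GFF that touch the boundary form a family of disjoint arcs, the arc loop ensemble (ALE). If a fair coin decides for each arc whether its height gap is reversed, the result is a Neumann GFF. Discrete counterparts have since been found for dimers \cite{LRR}.

One may ask whether this is a coincidence between two Gaussian examples. Behind this lies a more basic question: what \emph{are} the conformally invariant boundary conditions of the GFF?

Physicists have long expected more than two. Callan, Klebanov, Ludwig and Maldacena \cite{CKLM} and Polchinski and Thorlacius \cite{PT} argued that a cosine potential of one special period, placed on the boundary, produces a line of conformal boundary conditions joining Neumann to Dirichlet. Friedan \cite{Fr} proposed a complete list of the boundary states of the free boson, which was developed in \cite{GRW,GR,Ja}. These works deal with formal states subject to algebraic sewing constraints, and not with probability measures. The rigorous results \cite{LRV,Ga} on cosine boundary potentials concern periods on either side of the special one.

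The present paper answers the question, and the answer is that coin tossing on the ALE accounts for everything.

\medbreak
{\em (1) Biased coins also give conformally invariant boundary conditions.} Let $\Lambda_p$ be obtained from the Dirichlet GFF by reversing each height gap of the ALE with probability $p$. Then $\Lambda_p$ is a Dirichlet GFF plus an independent random harmonic function, whose law is a conformally invariant boundary condition (Theorem \ref{exist}). It is not Gaussian for $0<p<1/2$.

\medbreak
{\em (2) There are no others.} A conformally invariant boundary condition with a finite moment of some positive order is that of $\Lambda_p$ for a random $p\in[0,1/2]$ (Theorem \ref{class}). We assume neither Gaussianity nor any locality along the boundary, and the hypothesis mentions neither level lines nor $\lambda$. So the coupling of \cite{QW} is universal: each of these fields can be realized as a Dirichlet GFF plus a $4\lambda\Z$-valued function that is constant on the cells of its ALE.

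\medbreak
{\em (3) These fields are exactly solvable.} The correlation functions of $\exp(\pm 2\pi i\Lambda_p/4\lambda)$ are explicit determinants, polynomial in $4p(1-p)$ (Theorem \ref{formula}). This also gives a family of exact formulas for the ALE.

\medbreak
The proof of (1) rests on the observation that the probability of a given outcome of the coins factorizes over the \emph{endpoints} of the arcs, so that it does not depend on how the arcs are connected in the bulk. We combine this with the connection probabilities of level lines, which go back to \cite{KW,PW,LW} (see also \cite{KPS}). For (2), two ideas come from conformal field theory: the null-vector equations of \cite{BPZ}, and the use of far-apart insertions to constrain a boundary state, as in \cite{GRW,Ja}. Here the equations are derived from a probabilistic hypothesis and solved by elementary means, and the positivity of the measure cuts the solutions down to those realized in (1). For characterizations of the Dirichlet GFF itself, see \cite{BPR}.

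Section \ref{S2} collects what we need about level lines. Section \ref{S3} contains the definitions, the statements and some consequences. The construction is carried out in Section \ref{S4} and the classification in Section \ref{S5}. We end with some open questions.

\section{Background: The ALE and multiple level lines}\label{S2}

We work in the unit disc $\U$ and put $\cE(g)=(4\pi)^{-1}\int|\nabla g|^2$. The Dirichlet GFF $\Gamma$ has formal density $e^{-\cE}$, so that its covariance is $G(z,w)=\log|1-z\bar w|-\log|z-w|$. In this normalization,
$$2\lambda=\pi .$$
(Dividing the field by $\sqrt{2\pi}$ gives the normalization of \cite{QW}.) A \emph{test function} is smooth, compactly supported and has integral zero. Fields other than $\Gamma$ are considered up to additive constants.

Let $\cH$ be the space of real harmonic functions in $\U$ modulo constants, with locally uniform convergence. We write its elements as
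$$\varphi=F+\overline F,\qquad F(z)=\sum_{n\ge1}a_nz^n,\qquad\text{so that}\qquad \cE(\varphi)=\sum_{n\geq 1} n|a_n|^2 .$$
The Neumann GFF is $\Gamma+\varphi$, where the $a_n$ are independent standard complex Gaussians divided by $\sqrt n$, independent of $\Gamma$.

\medbreak
We use the following properties of the ALE of $\Gamma$, see \cite{ASW,AS,QW}. It is a countable family of disjoint simple arcs joining boundary points, and each compact subset of $\U$ meets finitely many of them. It is a M\"obius covariant function of $\Gamma$. The cells $O_j$ cut out by the arcs carry labels $\pm\lambda$, which are opposite on adjacent cells. Given the arcs and the labels, $\Gamma$ is in each $O_j$ the sum of its label and of an independent Dirichlet GFF $\Gamma_j$.

For an arc $e$, let $U_e$ be the component of $\U\setminus e$ that contains the adjacent cell with label $+\lambda$, and let $I_e=\partial U_e\cap\partial\U$. Let $(\theta_e)$ be independent Bernoulli variables with mean $p$. We define $\Lambda_p$ by
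\begin{equation}\label{def}
(\Lambda_p,\rho)=\sum_j(\Gamma_j,\rho)+2\lambda\sum_e(1-2\theta_e)\int_{U_e}\rho
\end{equation}
for test functions $\rho$. Only the arcs that meet a disc containing the support of $\rho$ contribute. We have $\Lambda_0=\Gamma$, and the main theorem of \cite{QW} states that \emph{$\Lambda_{1/2}$ is a Neumann GFF}.

\medbreak
We will explore the ALE from the boundary. Let $V\subset\U$ be a closed smooth Jordan domain, and call an arc \emph{large} if it meets $V$. A large arc has two \emph{end-pieces}, each running from one of its endpoints to the first visit to $V$. Let $S$ be the union of $\partial\U$, of the arcs that are not large, and of the end-pieces. Let $\Omega$ be the component of $\U\setminus S$ that contains the interior of $V$. The tips $x_1,\dots,x_{2n}$ of the end-pieces, listed counterclockwise, are boundary points of $\Omega$. Let $\cF_S$ be generated by $S$ and the labels along it.

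\begin{lemma}\label{stop}
The set $S$ is a local set, and $\cF_S$ is determined by the field outside $V$. Given $\cF_S$, the field $\Gamma$ in $\Omega$ is a GFF with boundary values $\pm\lambda$ that change sign at each tip. The remaining parts of the large arcs are its level lines issued from the tips.
\end{lemma}

\begin{proof}
The zero-level line of $\Gamma$ from a boundary point $y$ to a boundary point $y'$ is a concatenation of arcs, which includes all those that separate $y$ from $y'$. Its time-reversal is a level line of $-\Gamma$ \cite{WW,ASW}. Letting $y$ approach the endpoints of an arc, we see that $S$ is the closure of the union of the level lines of $\Gamma$ and $-\Gamma$ between a countable dense set of boundary points, each stopped on reaching $V$. Each stopped line is a local set determined by the field outside $V$, so the same holds for $S$. The conditional mean given $\cF_S$ is bounded by $\lambda$, because $S$ is contained in the ALE. Near any point of $\partial\Omega$ other than a tip the two sets coincide, so they have the same boundary values there \cite[Section 3]{SS}. Finally, the continuation of a stopped level line is the level line of the conditional field.
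\end{proof}

Level lines stopped away from the hole are also well defined and conformally covariant for a GFF in a doubly connected domain, and they agree with those obtained from the simply connected case by absolute continuity \cite[Section 3]{ALS}. The same is therefore true of $S$.

\medbreak
Finally, consider a simply connected domain $\Omega$ with marked boundary points $x_1,\dots,x_{2n}$, and signs $s\in\{\pm1\}^{2n}$ that sum to zero. Let $u_s$ be the bounded harmonic function whose boundary values are piecewise constant and jump by $2\lambda s_i$ at $x_i$. After mapping $\Omega$ onto $\U$, put $Z_s=\prod_{i<j}|x_i-x_j|^{s_is_j/2}$. Since $u_s=-\sum s_i\arg(z-x_i)$ in half-plane coordinates, Green's formula gives
\begin{equation}\label{ratio}
Z_s/Z_{s'}=\exp\Big(-\frac1{4\pi}\int_\Omega\big(|\nabla u_s|^2-|\nabla u_{s'}|^2\big)\Big),
\end{equation}
where the integral converges absolutely. For a non-crossing pairing $\alpha$ of the marked points, write $\alpha\sim s$ if paired points have opposite signs.

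\begin{lemma}[{\cite[Theorem 1.4]{PW}, \cite[Theorem 4.1]{LW}, \cite{BPW}}]\label{switch}
The level lines issued from the marked points, for the GFF with boundary values $u_s$, are $n$ disjoint curves that realize a pairing $\alpha\sim s$. Given these curves, the field consists of independent GFFs with constant boundary values in the complementary components. The law of the curves is $Z_s^{-1}\sum_{\alpha\sim s}\mu_\alpha$, where the finite measures $\mu_\alpha$ do not depend on $s$.
\end{lemma}

The measure $\mu_\alpha$ is the law of the multiple SLE$_4$ multiplied by its pure partition function. One can see its independence of $s$ by induction. On the event that $x_i$ is joined to $x_{i+1}$, the law multiplied by $Z_s$ is obtained by drawing a chordal SLE$_4$ with weight $|x_i-x_{i+1}|^{-1/2}$, and then using the same measure for the other $2n-2$ points in the remaining domain. Neither step involves $s_i$.

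\section{The classification: Statement and consequences}\label{S3}

A \emph{boundary condition} is a probability measure $\nu$ on $\cH$. The GFF with boundary condition $\nu$ is $\Gamma+\varphi$, where $\varphi$ has law $\nu$ and is independent of $\Gamma$. These are the fields that have the domain Markov property of the GFF inside the disc.

Conformal invariance of a boundary condition should mean more than M\"obius invariance in the disc: the field should be conformally invariant in other domains with the same boundary. We only require this for annuli, which we produce by conditioning the field to be constant on a hole. For a closed smooth Jordan domain $K\subset\U$, let
\begin{equation}\label{Q}
Q_K(\varphi)=\min\{\cE(g):\ g\in H^1_0(\U),\ \varphi-g\text{ is constant on }K\},
\end{equation}
and let $\varphi^K=\varphi-g$ for the minimizer $g$. Thus $\varphi^K$ is harmonic in $\U\setminus K$, constant on $K$, has no flux through $\partial K$, and has the same boundary behaviour as $\varphi$ on $\partial \U$. Let $\Gamma^K$ be $\Gamma$ conditioned to be constant on $K$, i.e., the Gaussian field associated with the subspace of $H_0^1(\U)$ of functions that are constant on $K$. Conditioning $\Gamma+\varphi$ to be constant on $K$ yields the field $\Gamma^K+\varphi^K$, where $\varphi$ now has the law
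$$\nu_K(d\varphi)\ \propto\ e^{-Q_K(\varphi)}\,\nu(d\varphi).$$
The field $\Gamma^K$ is conformally invariant, which leads to the following definition.

\medbreak\noindent
{\bf Definition.} The boundary condition $\nu$ is \emph{conformally invariant} if, for every conformal map $f:\U\setminus K\to\U\setminus K'$ that preserves $\partial\U$, the law of $\varphi^{K'}\circ f$ under $\nu_{K'}$ is the law of $\varphi^K$ under $\nu_K$.
\medbreak

This is in the spirit of conformal restriction \cite{LSW}, and it is a probabilistic form of Cardy's condition \cite{Ca}. Let $\omega(z,\cdot)$ denote harmonic measure in $\U$.

\begin{theorem}[Construction]\label{exist}
For $p\in[0,1]$, the series
\begin{equation}\label{series}
\varphi=2\pi\sum_e(p-\theta_e)\,\omega(\cdot,I_e)
\end{equation}
converges in $L^2$ modulo constants. If $\nu_p$ denotes its law, then $\Lambda_p$ is a GFF with boundary condition $\nu_p$. Every $\nu_p$, and every mixture of the $\nu_p$, is conformally invariant.
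\end{theorem}

\begin{theorem}[Classification]\label{class}
Let $\nu$ be a conformally invariant boundary condition such that $\E|\nabla\varphi(0)|^\eps<\infty$ for some $\eps>0$. Then $\nu=\int\nu_p\,m(dp)$ for a unique probability measure $m$ on $[0,1/2]$.
\end{theorem}

For $z_1,\dots,z_n\in\U$ and distinct $y_1,\dots,y_n\in\U$, put $B(y)=\prod_i (y-z_i)/(1-\bar z_iy)$ and
\begin{equation}\label{pick}
P_n(q)=\det\left[\frac{1-qB(y_j)\overline{B(y_k)}}{1-y_j\bar y_k}\right]_{j,k\le n}\Big/\ \det\left[\frac1{1-y_j\bar y_k}\right]_{j,k\le n}.
\end{equation}

\begin{theorem}[Correlation functions]\label{formula}
Under $\nu_p$, with $q=4p(1-p)$,
$$\E\exp\Big(i\sum_{j=1}^n\big(\varphi(z_j)-\varphi(y_j)\big)\Big)=P_n(q).$$
These identities characterize $\nu_p$. In particular, $\nu_{1-p}=\nu_p$.
\end{theorem}

Let us draw some consequences.

\smallskip
- \emph{Dirichlet and Neumann are the only Gaussian cases.} We will see that under the hypotheses of Theorem \ref{class}, the law of $a_1$ is rotationally invariant and
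\begin{equation}\label{four}
\E|a_1|^2=\int 4p(1-p)\,m(dp),\qquad \E|a_1|^4=2\,\E|a_1|^2 .
\end{equation}
A Gaussian $a_1$ would satisfy $\E|a_1|^4=2(\E|a_1|^2)^2$, which forces $m=\delta_0$ or $m=\delta_{1/2}$. Multiplying the Neumann harmonic function by $\sqrt q$, with $0<q<1$, therefore gives a M\"obius invariant boundary condition that is not conformally invariant.

\smallskip
- \emph{The Neumann GFF is the one that fluctuates most.} By \eqref{four} we have $\E|a_1|^2\le1$, with equality only for Neumann boundary conditions.

\smallskip
- \emph{The period $4\lambda$ is forced by conformal invariance.} Write $b=|z-y|/|1-z\bar y|$. Under $\nu_p$ with $0<p<1/2$, the variance of $\varphi(z)-\varphi(y)$ is $-2q\log(1-b^2)$ by \eqref{cov} below, and it diverges as $b\to1$. Nevertheless
$$\E\, e^{i(\varphi(z)-\varphi(y))}=1-qb^2\longrightarrow 1-q>0 .$$
So the field retains long-range order modulo $2\pi=4\lambda$.

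\smallskip
- \emph{Exact formulas for the ALE.} Put $\delta_e=2\pi\sum_j(\omega(z_j,I_e)-\omega(y_j,I_e))$. Averaging over the coins in \eqref{series} gives
$$\E\prod_e\big((1-p)e^{ip\delta_e}+pe^{-i(1-p)\delta_e}\big)=P_n\big(4p(1-p)\big).$$

\section{Proof of the construction}\label{S4}

In this section we prove Theorem \ref{exist}. We start with the covariance. Averaging over the coins in \eqref{def} shows that $\E(\Lambda_p,\rho)^2$ is an affine function of $q=1-(1-2p)^2$. Its values at $q=0$ and $q=1$ are known, so that
\begin{equation}\label{cov}
\E(\Lambda_p,\rho)^2=(1-q)\,\E(\Gamma,\rho)^2+q\,\E(\Lambda_{1/2},\rho)^2<\infty .
\end{equation}

\subsection*{Forgetting the connections}
Fix $V$ and use the notation of Lemma \ref{stop}. The boundary values of $\Gamma$ on $\partial\Omega$ are $u_\sigma$ for an alternating sequence $\sigma$. Put $s_i=-\sigma_i$ if the arc through $x_i$ is reversed, and $s_i=\sigma_i$ otherwise. Define
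$$\kappa(s)=\prod_{i:\,s_i=\sigma_i}\sqrt{1-p}\ \prod_{i:\,s_i\ne\sigma_i}\sqrt p .$$

\begin{proposition}\label{gibbs}
Given $\cF_S$, the sequence $s$ has probability $\kappa(s)Z_s/Z_\sigma$. Given $\cF_S$ and $s$, the restriction of $\Lambda_p$ to $\Omega$ is a GFF with boundary values $u_s$.
\end{proposition}

\begin{proof}
Every non-crossing pairing is compatible with $\sigma$. By Lemmas \ref{stop} and \ref{switch}, the remaining parts of the large arcs have conditional law $Z_\sigma^{-1}\sum_\alpha\mu_\alpha$. Given a pairing $\alpha$, the outcomes of the $n$ coins are in bijection with the sequences $s$ such that $\alpha\sim s$. Each arc has two tips, so the outcome $s$ has probability $\kappa(s)$, whatever $\alpha$ is. The joint law of $s$ and the curves is therefore
$$\kappa(s)\,Z_\sigma^{-1}\sum_{\alpha\sim s}\mu_\alpha=\frac{\kappa(s)Z_s}{Z_\sigma}\times Z_s^{-1}\sum_{\alpha\sim s}\mu_\alpha .$$
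This gives the law of $s$, and shows that given $s$ the curves are distributed as the level lines of the GFF with boundary values $u_s$. The components of the complement of the curves in $\Omega$ are cells of the ALE. In them, $\Lambda_p$ consists of independent Dirichlet GFFs plus constants whose jumps are prescribed by $s$. By Lemma \ref{switch}, this is also the description of the GFF with boundary values $u_s$.
\end{proof}

\subsection*{The harmonic part}
Let $V$ increase to $\U$ along a sequence. Consider the $\sigma$-field generated by $\cF_S$, by $s$ and by the coins of the arcs that are not large. It decreases as $V$ increases, and the conditional expectation of $(\Lambda_p,\rho)$ given it is $(u_s,\rho)$ as soon as $\rho$ is supported inside $V$. By \eqref{cov} and backward martingale convergence, the harmonic functions $u_s$ converge in $L^2$, locally uniformly, to some $\varphi\in\cH$. Since $V\subset\overline\Omega$, the Green's function of $\Omega$ converges to $G$. Proposition \ref{gibbs} then gives
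$$\E\,e^{i(\Lambda_p,\rho)}=\E\,e^{i(\Gamma,\rho)}\ \E\,e^{i(\varphi,\rho)} .$$
So $\Lambda_p$ is a GFF whose boundary condition is the law of $\varphi$. The case $p=0$ shows that $u_\sigma\to0$.

To identify $\varphi$, let $\omega_e^\Omega$ be the harmonic measure in $\Omega$ of the part of $\partial\Omega$ on the positive side of the large arc $e$. Modulo constants,
$$u_s=\pi\sum_{e\text{ large}}(1-2\theta_e)\,\omega^\Omega_e=(1-2p)u_\sigma+2\pi\sum_{e\text{ large}}(p-\theta_e)\,\omega^\Omega_e .$$
Given $\Gamma$, the variables $p-\theta_e$ are orthogonal, and $\omega_e^\Omega\to\omega(\cdot,I_e)$ for each $e$. The $L^2$ limit is therefore \eqref{series}.

\subsection*{Conformal invariance}
Fix $K$ and a test function $\rho$ supported in $\U\setminus K$, and put
$$\Psi(K,\rho)=\E\big[e^{-Q_K(\varphi)+i(\varphi^K,\rho)}\big].$$
We will show that $\Psi$ itself, without normalization, is conformally invariant. As $\Psi$ is linear in the law of $\varphi$, this also covers mixtures.

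Take $V$ so large that its interior contains $K$ and the support of $\rho$. For $u$ harmonic in $\Omega$, define $Q^\Omega(u)$ and $u^K$ as in \eqref{Q} with $H^1_0(\Omega)$ in place of $H^1_0(\U)$. Define $Q^V$ in the same way. By bounded convergence,
$$\Psi(K,\rho)=\lim_{V\uparrow\U}\E\big[e^{-Q^\Omega(u_s)+i(u_s^K,\rho)}\big].$$
Since $u_s$ is harmonic and $u_s-u_s^K$ vanishes on $\partial\Omega$, we have $(4\pi)^{-1}\int_\Omega(|\nabla u_s^K|^2-|\nabla u_s|^2)=Q^\Omega(u_s)$. We now sum over $s$, using Proposition \ref{gibbs} and \eqref{ratio}, and get
\begin{equation}\label{Y}
\Psi(K,\rho)=\lim_{V\uparrow\U}\E\big[e^{-Q^\Omega(u_\sigma)}\,Y_V(\rho)\big],
\end{equation}
where
$$Y_V(\rho)=\sum_s\kappa(s)\exp\Big(-\frac1{4\pi}\int_{\Omega\setminus K}\big(|\nabla u_s^K|^2-|\nabla u_\sigma^K|^2\big)+i(u_s^K,\rho)\Big).$$
Note that $\E[e^{-Q^\Omega(u_\sigma)}|Y_V(\rho)|]\le1$. The function $u_s^K$ is the bounded harmonic function in $\Omega\setminus K$ that has the boundary values of $u_s$ on $\partial\Omega$, is constant on $\partial K$ and has no flux. So $Y_V(\rho)$ is a conformally invariant function of the annulus $\Omega\setminus K$, of its tips and labels, and of $\rho$.

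It remains to interpret the weight in \eqref{Y}. Let $\psi$ be the harmonic part of $\Gamma$ in $V$. Comparing Cameron--Martin norms shows that the law of $\Gamma^K$ outside $V$ has density
$$d_V\,e^{-Q^V(\psi)},\qquad d_V^{-1}=\E\,e^{-Q^V(\psi)},$$
with respect to that of $\Gamma$. As $V\uparrow\U$, $\psi$ tends to $0$ locally uniformly in probability, so $d_V\to1$.

Given $\cF_S$, we have $\psi=u_\sigma+\psi'$, where $\psi'$ is the harmonic part in $V$ of a Dirichlet GFF in $\Omega$. Completing the square,
$$\E\big[e^{-Q^V(u_\sigma+\psi')}\,\big|\,\cF_S\big]=\E\big[e^{-Q^V(\psi')}\,\big|\,\cF_S\big]\exp\Big(-\min_g\big(Q^V(u_\sigma+g)+\cE(g)\big)\Big),$$
where $g$ ranges over the functions of $H_0^1(\Omega)$ that are harmonic inside $V$. The minimum is $Q^\Omega(u_\sigma)$. The first factor lies in $[d_V^{-1},1]$, because adding an independent harmonic function to $\psi'$ can only decrease it, by the same identity. Hence the density on $\cF_S$ of the law of $\Gamma^K$ lies between $e^{-Q^\Omega(u_\sigma)}$ and $d_Ve^{-Q^\Omega(u_\sigma)}$. With \eqref{Y}, this gives
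$$\Psi(K,\rho)=\lim_{V\uparrow\U}\E^K[Y_V(\rho)],$$
where under $\E^K$ the exploration is performed on $\Gamma^K$.

A conformal map from $\U\setminus K$ to $\U\setminus K'$ that preserves $\partial\U$ carries $\Gamma^K$ to $\Gamma^{K'}$, and the exploration to the exploration. It carries an exhausting sequence of domains $V$ to another one. The last formula holds along any such sequence, so $\Psi$ is conformally invariant and Theorem \ref{exist} is proved.

\section{Proof of the classification}\label{S5}

Throughout this section, $\nu$ satisfies the hypotheses of Theorem \ref{class} and $\E$ denotes expectation under $\nu$. We show that the exponential correlation functions solve a system of differential equations. This system leaves only one free constant at each order, and these constants turn out to be the moments of a measure on $[0,1]$.

\subsection*{Reparametrizing the boundary}
A map $f$ as in the definition extends to an analytic diffeomorphism of the circle. For $\varphi\in\cH$, expand $\varphi\circ f$ near the circle as a constant plus $2\Re\sum_{n\ge1}(\alpha_nz^n+\beta_nz^{-n})$; there is no logarithmic term since there is no flux. Let $f^*\varphi\in\cH$ have coefficients $\alpha_n+\bar\beta_n$. This is the harmonic function with boundary values $\varphi\circ f$, and $\varphi^{K'}\circ f=(f^*\varphi)^K$. Conformal invariance thus says that $f^*$ maps $\nu_{K'}$ to $\nu_K$. Equivalently, for measurable $\Phi\ge0$,
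\begin{equation}\label{quasi}
\E\big[\Phi(f^*\varphi)\,e^{-D_f(\varphi)}\big]=c_f\,\E[\Phi(\varphi)],\qquad D_f(\varphi):=Q_{K'}(\varphi)-Q_K(f^*\varphi),
\end{equation}
with $0<c_f<\infty$.

When $\varphi$ is a polynomial, the energy of $\varphi^{K'}$ is $\cE(\varphi)+Q_{K'}(\varphi)$. The conformal invariance of the energy then gives
\begin{equation}\label{D}
D_f(\varphi)=\cE(f^*\varphi)-\cE(\varphi)=-\frac1{4\pi^2}\iint_{(\partial\U)^2}\log\left|\frac{f^{-1}(x)-f^{-1}(y)}{x-y}\right|d\varphi(x)\,d\varphi(y).
\end{equation}
The kernel is analytic, so the last expression, read as a quadratic form in the coefficients, is valid on all of $\cH$ by continuity. For a M\"obius map we get $D_f=0$, so that $\nu$ is M\"obius invariant.

Now let $f_t$ be the flow of a real vector field on the circle that is a trigonometric polynomial. For small $t$, it is conformal and close to the identity on $\{1/10\le|z|\le10\}$, so \eqref{quasi} applies. The Fourier coefficients of the kernel in \eqref{D}, and their derivatives in $t$, are $O(4^{-|j|-|k|})$. Therefore
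\begin{equation}\label{taylor}
D_{f_t}(\varphi)=t\,X\cE+O(t^2\|\varphi\|^2),\qquad \|\varphi\|:=\max_{|z|\le1/2}|F'(z)|,
\end{equation}
where $X$ is the generator of $f_t^*$.

Put $a_{-n}=\bar a_n$. The complex linear combinations of these generators are spanned by the derivations $X_m$ associated with $z^{m+1}\partial_z$, which act by $X_ma_n=(n-m)a_{n-m}$. In $X_m\cE$ all but finitely many terms cancel in pairs. One finds $X_0\cE=X_{\pm1}\cE=0$ and, for $m\ge2$,
$$X_{-m}\cE=\sum_{0<j<m}j(m-j)\,a_ja_{m-j},\qquad X_m\cE=-\overline{X_{-m}\cE}.$$

\begin{lemma}\label{tails}
For every $r<1$, the variable $\max_{|z|\le r}|F'(z)|$ has Gaussian tails.
\end{lemma}

\begin{proof}
Put $\xi=|a_1|^\eps$ and $g(T)=\E(\xi-T)_+$, which is finite. By subharmonicity, $\|\varphi\|^\eps$ is at most a constant $c_0$ times the average of $((1-|z|^2)|F'(z)|)^\eps$ over the circle $|z|=3/4$. By M\"obius invariance, each of these variables has the law of $\xi$. So Jensen's inequality gives
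\begin{equation}\label{jensen}
\E\big(\|\varphi\|^\eps/c_0-T\big)_+\le g(T).
\end{equation}
Let $\mathcal A=\{\|\varphi\|^\eps\le2c_0\xi\}$. Outside $\mathcal A$ we have $(\xi-T)_+\le\frac12(\|\varphi\|^\eps/c_0-T)_+$ for $T\ge0$. It follows that $g(T)\le2\,\E[(\xi-T)_+1_{\mathcal A}]$.

Consider the four real vector fields $\tau X_{-2}-\bar\tau X_2$ with $\tau\in\{\pm1,\pm i\}$. By \eqref{taylor}, their flows satisfy $D_{f_t}=2t\Re(\tau a_1^2)+O(t^2\|\varphi\|^2)$. If $t>0$ is fixed and small, then at each point of $\mathcal A$ one of the four satisfies $-D_{f_t}\ge t|a_1|^2$. Taking $\Phi=1$ in \eqref{quasi} shows that $\E[e^{t|a_1|^2}1_{\mathcal A}]<\infty$. Hence $g(T)\le C\exp(-cT^{2/\eps})$, and $\|\varphi\|$ has Gaussian tails by \eqref{jensen}. Finitely many M\"obius images of the disc of radius $1/2$ cover the disc of radius $r$.
\end{proof}

By this lemma and \eqref{taylor}, we can differentiate \eqref{quasi} at $t=0$ whenever $\Phi$ is a polynomial in the coefficients, or the exponential of a continuous linear form on $\cH$. The derivative of $c_{f_t}$ is $-\E[X\cE]$, which vanishes by rotation invariance. We obtain
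\begin{equation}\label{ward}
\E[X_m\Phi]=\E[\Phi\,X_m\cE],\qquad m\in\Z .
\end{equation}
The choice $m=-2$, $\Phi=\bar a_1^2$ gives the second identity in \eqref{four}.

\subsection*{The differential equations}
Put $\tilde F(w)=\sum\bar a_nw^n$. Let $s_j=1$ for $j\le n$ and $s_j=-1$ for $n<j\le2n$. For $z,w\in\U^{2n}$, define
$$M_n(z,w)=\E[\Phi],\qquad\Phi=\exp\Big(i\sum_{j=1}^{2n}s_j\big(F(z_j)+\tilde F(w_j)\big)\Big).$$
By Lemma \ref{tails}, $M_n$ is holomorphic. For $w=\bar z$ and $y_j=z_{n+j}$, it is the expectation in Theorem \ref{formula}. The functions $M_n$ determine $\nu$. Indeed, they contain all the mixed moments of the bounded variables $e^{i(\varphi(z)-\varphi(0))}$, and $\varphi$ is continuous.

Summing geometric series, we find
\begin{align*}
\sum_{m\ge2}\zeta^{m-2}X_{-m}\cE&=F'(\zeta)^2,\\
\sum_{m\ge2}\zeta^{m-2}X_{-m}F(z)&=\frac{F'(z)-F'(\zeta)}{z-\zeta}+(\text{a term independent of }z),\\
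\sum_{m\ge2}\zeta^{m-2}X_{-m}\tilde F(w)&=\frac{wF'(\zeta)-w^3\tilde F'(w)}{1-\zeta w}.
\end{align*}
We insert this in \eqref{ward}, where the term independent of $z$ drops out because $\sum s_j=0$, and we take $\zeta=z_j$. Write $\partial_j=\partial/\partial z_j$ and $\partial_j'=\partial/\partial w_j$. Since $s_j^2=1$, we have $\partial_j^2\Phi=(is_jF''(z_j)-F'(z_j)^2)\Phi$; this is where the frequency $2\pi/4\lambda=1$ is singled out. It follows that $R=M_n$ satisfies, for every $j$,
\begin{equation}\label{pde}
\partial_j^2R+\sum_{k\ne j}\frac{s_js_k\partial_jR-\partial_kR}{z_j-z_k}+\sum_k\frac{s_js_kw_k\partial_jR-w_k^3\partial'_kR}{1-z_jw_k}=0 .
\end{equation}
The cases $m=-1$ and $m=0$ of \eqref{ward} give
\begin{equation}\label{mob}
\sum_k\partial_kR=\sum_kw_k^2\partial'_kR,\qquad\sum_kz_k\partial_kR=\sum_kw_k\partial'_kR .
\end{equation}
By complex conjugation, the same equations hold with the roles of $z$ and $w$ exchanged.

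All these equations still make sense with $2k$ variables $z$ and $2l$ variables $w$, each family having as many signs $+$ as signs $-$. A \emph{solution of type $(k,l)$} is a holomorphic function on $\U^{2k}\times\U^{2l}$ that satisfies them, and that is symmetric in each of the four groups of variables of the same family and sign. So $M_n$ is a solution of type $(n,n)$.

Suppose that $R$ is a solution of type $(k,l)$ and that $z_i$ and $z_j$ have opposite signs. The pole in \eqref{pde} shows that $(\partial_i+\partial_j)R=0$ on $\{z_i=z_j\}$. The restriction of $R$ to this hyperplane therefore does not depend on the common value of $z_i$ and $z_j$. The contributions of these two variables cancel in all the other equations, so the restriction is a solution of type $(k-1,l)$. The same applies to $w$. Thus a solution $R$ of type $(n,n)$ has restrictions $R_{k,l}$ of all types $k,l\le n$. Clearly, $(M_n)_{n-1,n-1}=M_{n-1}$.

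\subsection*{Solving the equations}
For variables $x_a$ with signs $t_a$, put
$$\cZ_t=\prod_{a<b}(x_a-x_b)^{t_at_b/2},\qquad\cD^t_a=\partial_a^2+\sum_{b\ne a}\frac{t_at_b\partial_a-\partial_b}{x_a-x_b}.$$
A direct computation shows that every $\cZ_t$ is annihilated by the operator
$$\mathcal B_a=\partial_a^2+\sum_{b\ne a}\Big(\frac{\partial_b}{x_b-x_a}-\frac1{4(x_b-x_a)^2}\Big)$$
of \cite{BPZ}. Consequently $\cD_a^t=\cZ_t^{-1}\mathcal B_a\cZ_t$, and for any two sequences of signs,
\begin{equation}\label{conj}
\cD_a^t\big(R\,\cZ_{t'}/\cZ_t\big)=(\cZ_{t'}/\cZ_t)\,\cD_a^{t'}R .
\end{equation}
In the variables $x=(z,1/w)$ with signs $t=(s,-s)$, equation \eqref{pde} reads $\cD^t_jR=0$, and \eqref{mob} expresses invariance under translations and dilations.

We regard $P_n(q)$ as a function of $(z,w)$, by writing $y_j=z_{n+j}$ and replacing $\bar z$ by $w$.

\begin{lemma}\label{picksol}
$P_n(q)$ is a polynomial in $q$ of degree exactly $n$, whose coefficients are solutions of type $(n,n)$. Its restriction of type $(n-1,n-1)$ is $P_{n-1}(q)$.
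\end{lemma}

\begin{proof}
The numerator in \eqref{pick} is holomorphic and alternating in the $y_j$ and in the $\bar y_k$, and the denominator is a Cauchy determinant. So $P_n$ is holomorphic and has the required symmetries. The coefficient of $(-q)^n$ is $\prod_j|B(y_j)|^2$, which is not identically zero.

Write $y^*=1/\bar y$. Then $\overline{B(y)}=1/B(y^*)$, and in both determinants we may replace the kernel by $C_{jk}=1/(y_j-y_k^*)$. Laplace's expansion gives
$$P_n(q)=\sum_{|A|=|A'|}\pm\, q^{|A|}\ \frac{\det C_{A,A'}\,\det C_{A^c,A'^c}}{\det C}\ \frac{\prod_{j\in A}B(y_j)}{\prod_{k\in A'}B(y_k^*)} .$$
Let $J$ be the set of variables $y_j$, $j\in A$, and $y_k^*$, $k\in A'$. By Cauchy's formula, the coefficient of $q^{|A|}$ in the corresponding term is
$$\pm\prod_{a\in J,\,b\notin J}(x_a-x_b)^{-t_at_b}=\pm\,\cZ_{t'}/\cZ_t,$$
where $t'$ is obtained from $t$ by changing the signs in $J$. This ratio satisfies \eqref{pde} by \eqref{conj}. Both $t$ and $t'$ sum to zero, so it is invariant under all M\"obius maps of the variables $x$. This gives \eqref{mob} and, using $x\mapsto1/x$, the equations with $z$ and $w$ exchanged.

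Finally, let $z_n=y_n$ and write $B=b\hat B$, where $b$ is the factor that vanishes at $y_n$. With $k(y,y')=1/(1-y\bar y')$, we have
$$k(y,y')-k(y,y_n)k(y_n,y')/k(y_n,y_n)=b(y)\overline{b(y')}\,k(y,y').$$
The Schur complement of the last diagonal entry in the numerator of \eqref{pick} thus has entries $b(y_j)\overline{b(y_k)}\,\big(1-q\hat B(y_j)\overline{\hat B(y_k)}\big)\,k(y_j,y_k)$. The denominator is the case $q=0$, so the ratio is $P_{n-1}(q)$.
\end{proof}

\begin{lemma}\label{plus}
A translation invariant polynomial $h(x_1,\dots,x_N)$ that satisfies $\cD_a^th=0$ for all $a$, with all signs $t_a=+1$, is constant.
\end{lemma}

\begin{proof}
We may assume that $h\ne0$ is homogeneous of degree $d$, and we use induction on $N$. The case $N\le1$ is trivial. Write $h=\sum_m(x_1-x_N)^{d-m}h_m(x_2,\dots,x_N)$, with $h_m$ translation invariant and homogeneous of degree $m$. Let $m$ be minimal with $h_m\ne0$. In the equations with $a\ge2$, the terms of lowest order in the differences of $x_2,\dots,x_N$ say that $h_m$ solves the same system in $N-1$ variables. So $m=0$, and $h(x,y,\dots,y)=c(x-y)^d$ with $c\ne0$. At such a point, translation invariance turns the equation with $a=1$ into $d(d-1)+Nd=0$. Hence $d=0$.
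\end{proof}

\begin{lemma}\label{unique}
The solutions $R$ of type $(n,n)$ with $R_{n-1,n-1}=0$ form a space of dimension at most one.
\end{lemma}

\begin{proof}
Let $R\ne0$ be such a solution, and choose $(k,l)$ with $R_{k,l}\ne0$ and $k+l$ minimal. Let $H$ be the lowest-degree homogeneous part of the Taylor expansion of $R_{k,l}$ at the origin. Let $\Pi_k(z)$ be the product of the $k^2$ differences $z_i-z_j$ with $s_i=1$ and $s_j=-1$. By minimality, $R_{k,l}$ vanishes wherever one of these differences does, so $\Pi_k(z)$ divides $H$.

The lowest-order parts of \eqref{pde} and \eqref{mob} say that, for fixed $w$, the polynomial $H$ is translation invariant in $z$ and satisfies $\cD^s_jH=0$ in the variables $z$ alone. Up to a constant factor, $\Pi_k$ equals $\cZ_{(1,\dots,1)}/\cZ_s$. By \eqref{conj} and Lemma \ref{plus}, $H/\Pi_k(z)$ does not depend on $z$. The same argument applies to $w$, so $H=c\,\Pi_k(z)\Pi_l(w)$ with $c\ne0$.

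The second equation in \eqref{mob} forces $k^2=l^2$. For $k<n$, the function $R_{k,k}$ is a restriction of $R_{n-1,n-1}=0$, so $k=l=n$. We have shown that the expansion of every nonzero element of our space starts with a nonzero multiple of $\Pi_n(z)\Pi_n(w)$. The lemma follows.
\end{proof}

\begin{proposition}\label{mix}
There is a unique probability measure $\mu$ on $[0,1]$ such that $M_n=\int P_n(q)\,\mu(dq)$ for all $n$.
\end{proposition}

\begin{proof}
We first construct a linear form $L$ on polynomials in $q$, with $L(1)=1$, such that $M_n=L(P_n)$ for all $n$. Suppose that $L$ is defined in degrees less than $n$ and that $M_{n-1}=L(P_{n-1})$. Extend it to degree $n$ arbitrarily. By Lemma \ref{picksol}, both $M_n-L(P_n)$ and the leading coefficient of $P_n$ belong to the space of Lemma \ref{unique}, and the latter is not zero. So there is exactly one value of $L(q^n)$ for which $M_n=L(P_n)$.

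Now take $w=\bar z$ and let the hyperbolic distances between the $2n$ points tend to infinity. Divide the $(j,k)$ entries of both matrices in \eqref{pick} by $\sqrt{k(y_j,y_j)k(y_k,y_k)}$. The off-diagonal entries then tend to $0$, and $|B(y_j)|\to1$. So $P_n(q)\to(1-q)^n$, coefficient by coefficient.

For points $\zeta_1,\dots,\zeta_N$ of $\U$, consider
$$W=\Big|\frac1N\sum_{j=1}^Ne^{i\varphi(\zeta_j)}\Big|^2\in[0,1].$$
We expand $W^n$ and separate the terms with a repeated index. As the mutual distances of the $\zeta_j$ tend to infinity, this gives
$$\limsup\big|\E W^n-L((1-q)^n)\big|\le C_n/N .$$
Letting $N\to\infty$, we see that $(L((1-q)^n))_{n\ge0}$ is a limit of moment sequences of probability measures on $[0,1]$. By compactness it is itself such a sequence. So $L$ is integration against a probability measure $\mu$ on $[0,1]$, and $\mu$ is determined by its moments.
\end{proof}

\subsection*{Conclusion}
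By Theorem \ref{exist} and \eqref{cov}, Proposition \ref{mix} applies to $\nu_p$. Let $\mu_p$ be the resulting measure. We claim that it is the Dirac mass at $4p(1-p)$.

With $y_1=0$ we have $P_1(q)=1-q|z_1|^2$. Expanding $M_1$ at the origin shows that, in Proposition \ref{mix}, the mean of $\mu$ is always $\E|a_1|^2$. For $\nu_p$ this is $4p(1-p)$, by \eqref{cov}.

To see that $\mu_p$ has no variance, fix $z\ne y$ and put $b=|z-y|/|1-z\bar y|$. Choose a test function $\rho$ such that $(\varphi,\rho)=\varphi(z)-\varphi(y)$ for all $\varphi\in\cH$. Let $\rho_t$ be its image under M\"obius maps that push its support towards the boundary point $1$.

The probability that some arc meets both a fixed disc containing the support of $\rho$ and the image of this disc tends to $0$. Indeed, only finitely many arcs meet the first disc, and almost surely none of them ends at $1$. Outside this event, $e^{i(\Lambda_p,\rho)}$ and $e^{i(\Lambda_p,\rho_t)}$ are conditionally independent given $\Gamma$. Their conditional expectations are a fixed bounded function of $\Gamma$ and of its M\"obius image. The Gaussian field $\Gamma$ is mixing under these maps, since its covariances tend to $0$. So the two variables decorrelate.

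After dividing by the Gaussian contribution of $\Gamma$, this says that $M_2$, evaluated at the pair $(z,y)$ and its image, tends to $M_1^2$. On the other hand, the normalized matrices in \eqref{pick} become diagonal, and $P_2(q)\to(1-qb^2)^2$. Hence
$$\int(1-qb^2)^2\,\mu_p(dq)=\Big(\int(1-qb^2)\,\mu_p(dq)\Big)^2,$$
which proves the claim, and with it Theorem \ref{formula}.

Finally, let $\nu$ be as in Theorem \ref{class} and let $\mu$ be given by Proposition \ref{mix}. The map $p\mapsto4p(1-p)$ is a bijection from $[0,1/2]$ onto $[0,1]$. Let $m$ be the pull-back of $\mu$ under it. Then $\nu$ and $\int\nu_p\,m(dp)$ have the same functions $M_n$, so they are equal. The uniqueness of $m$ follows from that of $\mu$. This proves Theorem \ref{class}, and also the first identity in \eqref{four}.

\section{Further questions and remarks}

\begin{enumerate}
\item Fix the additive constant so that $\Lambda_p-\Gamma$ takes values in $4\lambda\Z$. The reversed arcs are then the level arcs with height in $2\lambda+4\lambda\Z$, and the others have height in $4\lambda\Z$. So $\Lambda_p$ is the limit, as $V\uparrow\U$, of the Neumann field $\Lambda_{1/2}$ weighted by $(2p)^{N_1}(2-2p)^{N_0}$, where $N_1$ and $N_0$ count the large arcs of the two kinds. This is a boundary potential of period $4\lambda$ with partition function exactly $1$, and $4\lambda$ is the special period of \cite{CKLM,PT}. We do not study other regularizations of that potential here.

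\item We do not know whether the moment assumption in Theorem \ref{class} can be removed. It is used only to start the proof of Lemma \ref{tails}.

\item We have classified fields modulo constants, with a single boundary condition on the whole circle. For fields with values in $\mathbb R/4\lambda\Z$, we expect the extremal boundary conditions to be parametrized by $\E\,e^{i\varphi(0)}$, ranging over the closed unit disc, with Neumann at the centre and Dirichlet on the boundary. It would also be natural to classify mixed boundary conditions.

\item In \cite{QW}, the Neumann GFF is related to soups of reflected Brownian loops. Is there a loop-soup description of $\Lambda_p$ for $0<p<1/2$?
\end{enumerate}

\end{document}
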